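# Maps between stabilized cotangent bundles are families of finite spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the space of maps between any two cotangent bundles in the ∞-category of stabilized Liouville sectors. Such a map is a map of the bases over $BU$, together with a twisted family of finite spectra carrying a smooth structure. The smooth structures on a given spectrum form the stable $h$-cobordism space of a point. This is a symplectic analogue, for cotangent bundles, of Tanaka's description of thickened manifolds as spaces over $BO$. We deduce that Lagrangian disks in $T^*D^n$ are classified up to stable isotopy by finite spectra. We also show that the terminal ind-sector has the homotopy type of $BU$. No holomorphic curves are used.

## 1. Introduction

Put $I=[-1,1]$. Let $\mathsf{Mfld}^\diamond$ be the ∞-category of compact manifolds and codimension zero embeddings, with $P$ identified with $P\times I$. Tanaka [T] proves that it is the ∞-category of finite spaces over $BO$. In terms of stable frame bundles,
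$$\hom_{\mathsf{Mfld}^\diamond}(P,Q)\simeq \operatorname{Map}_O(\operatorname{Fr}P,\operatorname{Fr}Q),\qquad O\simeq\operatorname{End}_{\mathsf{Mfld}^\diamond}(pt).$$

The symplectic counterpart is the ∞-category $\mathsf{Liou}^\diamond$ of Lazarev–Sylvan–Tanaka [LST1]. Its objects are Liouville sectors, its morphisms are sectorial embeddings, and $X$ is identified with $X\times T^*I$. Tanaka's paper was motivated by $\mathsf{Liou}^\diamond$, and records that no analogous description of it is known. We give one for the full subcategory of cotangent bundles.

Write $\hom$ for mapping spaces in $\mathsf{Liou}^\diamond$, and set $\mathcal M=\hom(pt,pt)$. Concretely, $\mathcal M$ is the stable space of parametrized Lagrangian disks in $T^*I^n$ with Legendrian boundary. Cotangent lifts give a map of monoids $O\to\mathcal M$.

**Theorem 1.1.** *For all compact manifolds $P$ and $Q$, possibly with corners,*
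$$\hom(T^*P,T^*Q)\simeq \operatorname{Map}_O\big(\operatorname{Fr}P,\ \operatorname{Fr}Q\times_O\mathcal M\big).$$
*Equivalently, $X\mapsto\hom(pt,X)$ is a fully faithful functor from cotangent bundles to $\mathcal M$-spaces, sending $T^*Q$ to $\operatorname{Fr}Q\times_O\mathcal M$.*

It remains to say what $\mathcal M$ is. Let $\mathcal F_N$ be the space of $C^1$ functions $F:\mathbb R^N\to\mathbb R$ that are positively homogeneous of degree two and have no critical point other than $0$. Passing to $W_F=\{F\le0\}\cap S^{N-1}$ identifies $\mathcal F_N$, up to homotopy, with the space of compact codimension zero submanifolds of $S^{N-1}$. Let $\mathcal F=\operatorname{colim}_k\mathcal F_{2k}$, where we stabilize by adding the form $\mathfrak q(w_1,w_2)=-w_1w_2$. Writing $S$ for unreduced suspension, we get a map to the ∞-groupoid of finite spectra,
$$c:\mathcal F\to(\mathsf{Sp}^{\rm fin})^\simeq,\qquad F\in\mathcal F_{2k}\ \mapsto\ \Sigma^{-k}\Sigma^\infty SW_F .$$
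We think of a point of $\mathcal F$ as a finite spectrum with a smooth structure.

**Theorem 1.2.**

*(a) Taking derivatives gives a fiber sequence $\mathcal F\to\mathcal M\to U$.*

*(b) Every fiber of $c$ is equivalent to the stable $h$-cobordism space $\mathcal H(pt)$.*

By [WJR], $\mathcal H(pt)$ is the fiber of the unit map $QS^0\to A(pt)$ to Waldhausen's $K$-theory. Together the two theorems say that a stable embedding $T^*P\to T^*Q$ is a map $P\to Q$ over $BU$, plus a section of a fibration over $P$ with fiber $\mathcal F$.

**Corollary 1.3.** *The set $\pi_0\mathcal M$ is the set of equivalence classes of finite spectra, modulo $E\sim\Sigma^2E$. Every Lagrangian disk with Legendrian boundary in a cotangent bundle $T^*Q$ is stably isotopic to a graphical disk of Abouzaid–Seidel [AS], placed over a chart of $Q$.*

**Corollary 1.4.** *Every fiber of $\hom_{\mathsf{Mfld}^\diamond}(P,Q)\to\hom(T^*P,T^*Q)$ has finitely many components and finite homotopy groups. These fibers need not be empty or contractible: $\pi_9O\to\pi_9\mathcal M$ is not surjective.*

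Tanaka also leaves open the homotopy type of the terminal object of $\operatorname{Ind}(\mathsf{Liou}^\diamond)$. A terminal object is the formal colimit of all objects, so the following settles this.

**Theorem 1.5.** *The map $\operatorname{colim}_{X\in\mathsf{Liou}^\diamond}X\to BU$ classifying tangent bundles is an equivalence of spaces.*

**Remark 1.6 (Precedents).** Lazarev–Sylvan [LS] showed, for simply connected $Q$, that a null-homotopic Lagrangian in $T^*Q$ is isomorphic in the wrapped Fukaya category to a complex of copies of a cotangent fiber. The case $P=pt$ of Theorem 1.1 lifts this, for disks, to a statement about isotopies in families. The disks of [AS] are also the basis of the localizations in [LST2].

Generating functions have been used to map spaces of Lagrangians and Legendrians to $h$-cobordism spaces and to Waldhausen's tubes [EG, K, ACGK, CP]. Tubes also underlie the counterexample to the nearby Lagrangian conjecture in [OAI]. Those works produce invariants. Here we show that, after stabilization, invariants of this kind determine the entire space of disks. We know of no earlier computation of $\mathcal M$, or of $\pi_0\mathcal M$.

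Three ideas are borrowed. Proposition 3.3 is a stable, parametrized relative of the theorem of Courte–Ekholm [CE] that the double of a Lagrangian disk is the Legendrian unknot. Lemma 3.7 is a version of the Sikorav–Chekanov lifting theorem [S, C], for homogeneous functions as in Givental [G]. Proposition 4.2 follows the strategy in [T] of comparing two composites with thickening.

Here is a sketch of the proof. A map $pt\to T^*Q$ is a Lagrangian plane in $T^*Q\times\mathbb C^N$ that avoids the zero section at infinity. If we drop the avoidance condition, a plane is stably determined by its derivative at one point. We then enlarge the space of planes, without changing its homotopy type, by allowing the zero section to be replaced by the graph of $dF$. In this model, dropping the condition is stably a fibration. Its fiber over a cotangent fiber is $\mathcal F$, whatever $Q$ is.

### 1.1 Scope

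All results are stable. Theorems 1.1 and 1.2 concern cotangent bundles; we do not compute maps into a general Weinstein sector. We determine the base and the fibers of $c$, but not its classifying map.

### 1.2 Conventions

A space of smooth objects means the simplicial set of smooth families. Families of $C^1$ functions are only required to be continuous in the $C^1$ topology. The conditions "bounded" and "outside a compact set" are uniform over compact families. Colimits, fibers and quotients are homotopical.

For a Liouville form $\lambda$ we write $Z$ for its Liouville field and $z\mapsto r\cdot z$ for the flow at time $\log r$. The *core* is the set of points that do not escape to infinity. Its complement is the symplectization of a contact manifold $\partial_\infty X$. We write $\operatorname{Fr}^U(X)$ for the stable bundle of bases of Lagrangian subspaces of $TX$, which is equivalent to the stable unitary frame bundle.

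We work in the component of $\mathsf{Liou}^\diamond$ in which a sector of dimension $2n$ is compared with $T^*I^n$. From [LST1] we use the description of mapping spaces recalled in §2.2. We also use that $\mathsf{Liou}^\diamond$ is symmetric monoidal with $T^*I$ invertible. Dimensions are always taken to be large.

## 2. From sectorial embeddings to Lagrangian planes

### 2.1 Preliminaries on Liouville flows

**Notation 2.1.** From now on $Q$ is the interior of the given compact manifold. It has dimension $d$ and carries a complete metric. Put $X_N=T^*Q\times T^*\mathbb R^N$, with coordinates $(q,p,x,y)$ and the Sasaki metric, and put $\xi=(p,y)$. For $0\le\theta\le\frac12$ let
$$\lambda_\theta=p\,dq+(1-\theta)\,y\,dx-\theta\,x\,dy .$$
The flow scales $(q,p,x,y)$ with weights $(0,1,\theta,1-\theta)$. Thus $\lambda_0$ is the canonical form, while $\lambda_{1/2}$ is radial on $T^*\mathbb R^N=\mathbb C^N$.

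**Lemma 2.2.** *Let $\mu_s$ be a family of Liouville forms with complete fields $Z_s$, and let $\varrho\geq 0$ be a function. Suppose that the $\mu_s$ agree on $\{\varrho\le R\}$, and that $C^{-1}\varrho\le Z_s\varrho\le C\varrho$ on $\{\varrho\ge R\}$. Then there is an isotopy $\psi_s$, equal to the identity on $\{\varrho\le R\}$, with $\psi_s^*\mu_s=\mu_0$. The maps $\psi_s^{\pm1}$ preserve the class of sets on which $\varrho$ is bounded.*

*Proof.* Every backward trajectory enters $\{\varrho<R\}$ and stays there. Define $\psi_s$ by flowing backward along $Z_0$ into this set, and then forward along $Z_s$ for the same time. ∎

**Construction 2.3 (Straightening).** Call a function $h$ on $X_N$ *tame* if $h$ and $dh$ are bounded. Let $(\lambda,\varrho)$ be either $(\lambda_0,|\xi|)$ or $(\lambda_{1/2},|(x,p,y)|)$. Choose a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
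$$h_s=\big(1-s+s\chi(\varrho/R)\big)\,h .$$
The Liouville field of $\lambda+dh_s$ differs from $Z$ by a field that is bounded independently of $R\geq1$. Also $\varrho/2\le Z\varrho\le\varrho$ and $|d\varrho|\le1$. So for large $R$, Lemma 2.2 gives $\psi_s$ with $\psi_s^*(\lambda+dh_s)=\lambda+dh$.

### 2.2 The stabilized mapping spaces

A *sectorial embedding* $j:Y\to X$ is a proper codimension zero embedding with $j^*\lambda=\lambda+df$, where $f$ has compact support. These form a space $\operatorname{Emb}(Y,X)$. The mapping space of [LST1] is the colimit of the spaces $\operatorname{Emb}(Y\times T^*I^k,X\times T^*I^k)$.

The product $j\times\mathrm{id}$ is usually not sectorial. So one stabilizes by first deforming the form on $X$ until $j$ preserves it, and then taking the product. For cotangent bundles this takes the following form.

**Definition 2.4.** Let $Y$ be the cotangent bundle of a compact manifold. A *tame embedding* $Y\to X_N$ is a pair $(h,j)$, where $h$ is tame, $j$ is a codimension zero embedding, $j^*(\lambda_0+dh)=\lambda$, and $|\xi|\circ j$ is proper. We write $\operatorname{Emb}^t(Y,X_N)$ for the space of these.

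For fixed $j$, the possible $h$ form a convex set.

**Lemma 2.5.** *The pairs with $h$ compactly supported form a space equivalent both to $\operatorname{Emb}(Y,X_N)$ and to $\operatorname{Emb}^t(Y,X_N)$.*

*Proof.* For the first claim, extend $-f\circ j^{-1}$ to $X_N$. For the second, deform a compact family by $(h_s,\psi_s\circ j)$. The function $h_1$ has compact support on the image of $\psi_1\circ j$, so we may then cut it off away from this image. If $R$ is large, pairs that were already compactly supported do not move. ∎

Thus, once $P$ has been thickened so that $\dim P=d$ (thicken $Q$ first if necessary),
$$\hom(T^*P,T^*Q)=\operatorname{colim}_N\operatorname{Emb}^t\big(T^*(P\times I^N),X_N\big),$$
with transition maps $(h,j)\mapsto(h,j\times\mathrm{id})$. We also need a formula for stabilization that stays among sectorial embeddings.

**Construction 2.6 ($\sigma$).** Give $T^*\mathbb R^M$ the form $\lambda_\theta$. A *gauge* is a smooth function $\rho(y)>0$ that equals $1$ near $y=0$ and satisfies $Z\rho=\rho$ outside a compact set of values of $y$. Gauges form a convex set. If $j^*\lambda=\lambda+df$, put $\hat f(z,y)=f(\rho(y)^{-1}\cdot z)$ and
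$$\sigma_\rho j\,(z,x,y)=\big(\rho\cdot j(\rho^{-1}\cdot z),\ x-\hat f\,\nabla\rho,\ y\big).$$
The first component pulls $\lambda$ back to $\lambda+\rho\,d\hat f$. Since $\lambda_\theta=-x\,dy+(1-\theta)d(x\cdot y)$, we obtain
$$(\sigma_\rho j)^*\lambda=\lambda+d\big((\rho-Z\rho)\hat f\big).\tag{2.1}$$
Substitution shows that $\sigma_\rho$ respects composition. It also shows that $\sigma_{\rho'}\sigma_\rho=\sigma_{\rho''}$ for the gauge $\rho''(y,y')=\rho'(y')\,\rho(\rho'(y')^{-1}\cdot y)$. We write $\sigma$ when $M=1$ and the gauge is fixed.

**Lemma 2.7.** *For $\theta=0$ and $x\in I$, the map $\sigma$ preserves sectorial embeddings. Under Lemma 2.5 it is homotopic to stabilization.*

*Proof.* The first claim follows from (2.1). For the second, let $h$ be compactly supported with $h\circ j=-f$. Apply the same formula to $\rho_s=1-s+s\rho$. The map $\sigma_{\rho_s}j$, paired with $(\rho_s-Z\rho_s)(y)\,h(\rho_s^{-1}\cdot z)$, is a path of tame embeddings from $j\times\mathrm{id}$ to $\sigma j$. ∎

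### 2.3 Planes

**Definition 2.8.** Let $V=\mathbb R^n$ carry a diagonal action of $\mathbb R_{>0}$ with positive weights. A *plane* is a proper Lagrangian embedding $\ell:V\to X$ that intertwines the generator of this action with $Z$ outside a compact set.

We have $\ell^*\lambda=df$ for a unique compactly supported $f$. Setting $x=0$ in Construction 2.6 defines the plane
$$\sigma_\rho\ell\,(v,y)=\big(\rho\cdot\ell(\rho^{-1}\cdot v),\ -\hat f\,\nabla\rho,\ y\big),$$
where $y$ has weight $1-\theta$. The derivative of $\ell$ at $0$ is its *frame*. Taking frames commutes with $\sigma$.

**Lemma 2.9.** *Restriction to $T_0^*I^n$ is an equivalence from $\operatorname{Emb}(T^*I^n,X)$ to the space of planes with all weights one. Here $X$ is $X_N$ with any of the forms $\lambda_\theta$.*

*Proof.* The inclusions $\epsilon I^n\subset I^n$ are isotopy equivalences, so we may work with germs along $T_0^*I^n$.

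Given a family of planes, choose compatible almost complex structures that are invariant under the flow along the ends. Weinstein's construction of a neighborhood, by the exponential map and Moser's argument, is then equivariant along the ends. By compactness modulo the flow, it embeds $T^*(\epsilon I^n)$ for some $\epsilon$. The difference of the two Liouville forms is closed and compactly supported, so the embedding is sectorial.

If $j$ and $j'$ extend the same plane, then $g=j^{-1}j'$ fixes $\{q=0\}$ pointwise. Conjugate $g$ by $(q,p)\mapsto(sq,p)$. Since $g$ is symplectic, the conjugates extend smoothly to $s=0$, where they equal the identity. They are equivariant outside a fixed compact set. This deformation is canonical, so extensions exist and are unique in families. ∎

### 2.4 Passing to the radial form

Let $\operatorname{Pl}_N$ be the space of planes in $(X_N,\lambda_{1/2})$, where $V=\mathbb R^d\times\mathbb R^N$ has weights $(1,\frac12)$. Let $\operatorname{Pl}^\circ_N$ consist of those for which $|\xi|\circ\ell$ is proper. These are the planes that avoid the zero section at infinity.

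**Proposition 2.10.** *There is an equivalence $\hom(pt,T^*Q)\simeq\operatorname{colim}_\sigma\operatorname{Pl}^\circ_N$. It respects frames and is natural for open embeddings of $Q$.*

*Proof.* Consider the space of pairs $(\theta,\ell)$, where $\ell$ is a plane for $\lambda_\theta$ with source weights $(1,1-\theta)$ and $|\xi|\circ\ell$ is proper. Using gauges that depend smoothly on $\theta$, these spaces form a sequence in $N$. The sequence is natural in $Q$ and maps to frames. By Lemmas 2.7 and 2.9, its part over $\theta=0$ has colimit $\hom(pt,T^*Q)$. It therefore suffices to show that each of these spaces is a product over $[0,\frac12]$.

Choose $\beta:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$\mu_\theta=\lambda_0-\theta\,d\big(\beta(|\xi|)\,x\cdot y\big).$$
This equals $\lambda_\theta$ on $\{|\xi|\ge2\}$. Its Liouville field $Z'$ satisfies $Z'|\xi|=|\xi|-\theta\beta|y|^2/|\xi|$ and moves $(q,x)$ at speed $O(|x|)$. So $Z'$ is complete, and Lemma 2.2 gives $\psi_\theta$ with $\psi_\theta^*\mu_\theta=\lambda_0$.

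The map $\psi_\theta$ preserves a cotangent fiber over a point with $x=0$. Identify this fiber with $V$. Then $\ell\mapsto\psi_\theta\circ\ell\circ\psi_\theta^{-1}$ is the required trivialization. ∎

## 3. The space of planes

In this section $X_N$ carries the form $\lambda=\lambda_{1/2}$.

### 3.1 Unconstrained planes are frames

A *Darboux cone* is a subset $\Delta=[a,\infty)\times\Box$, with $a>0$, of the symplectization of $J^1\mathbb R^{n-1}$. Here $\Box$ is a compact box centered at the origin. We define $\operatorname{Emb}(\Delta,X)$ as for sectors.

**Lemma 3.1.** *Let $X$ be $X_N$ or a sector. Suppose its core lies in a submanifold of codimension $k$. Then the connectivity of the derivative map $\operatorname{Emb}(\Delta,X)\to\operatorname{Fr}^U(X)$ tends to infinity with $k$.*

*Proof.* The deformation $j\mapsto r^{-1}\cdot j(r\cdot{-})$, for $r\geq1$, fixes the embeddings that preserve $\lambda$. For large $r$ it carries any compact family into them. Such embeddings are the same as coorientation-preserving contact embeddings $\Box\to\partial_\infty X$.

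Conjugating by the contact dilations of $J^1\mathbb R^{n-1}$ identifies the latter, up to homotopy, with the unitary frames of the contact distribution. This is the proof of the contact disk theorem [Ge, §2.6], with parameters. Finally, $U(n-1)\to U$ is highly connected, and so is $\partial_\infty X\to X$ by general position. ∎

**Lemma 3.2.** *Let $Y_i\to Y_i'$ be a map of sequences of spaces. Suppose that for every $k$ and every map $K\to Y_i$ from a finite complex, some composite $K\to Y_j$ factors up to homotopy through a space $T\to Y_j$ for which $T\to Y_j'$ is $k$-connected. Then the map on colimits is an equivalence.*

*Proof.* A sphere in a fiber of $Y_i\to Y_i'$ eventually lifts to a fiber of $T\to Y'_j$, where it is null-homotopic if $k$ is large. Taking $K$ empty shows that the fibers are eventually non-empty. ∎

**Proposition 3.3.** *The frame map $\operatorname{colim}_\sigma\operatorname{Pl}_N\to\operatorname{Fr}^U(T^*Q)$ is an equivalence.*

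*Proof.* Let $\ell$ range over a compact family in $\operatorname{Pl}_N$, with $N$ as large as we like, and put $n=d+N$. Fix a diffeomorphism $\iota:V\to T^*_0I^n$ that is equivariant outside a compact set. By Lemma 2.9 we may assume that $\ell=j\circ\iota$, for a family of sectorial embeddings $j$ with primitives $f$. Then $\sigma\ell=\sigma j\circ\sigma\iota$, where $\sigma j$ is defined on $T^*I^n\times\mathbb C$.

*Step 1: replacing $\sigma j$ by a sectorial embedding.* Choose a compactly supported $h$ on $X_N$ with $h\circ j=-f$, and put $h'=(\rho-Z\rho)(y)\,h(\rho^{-1}\cdot z)$. This function is tame, and $(\sigma j)^*(\lambda+dh')=\lambda$ by (2.1). Straightening $h'$ gives a sectorial embedding
$$J=\psi_1\circ\sigma j:T^*I^n\times\mathbb C\to X_{N+1}.$$
The support of $h'$ meets $\sigma\ell$ in a compact set. So for large $R$, the part of $\sigma\ell$ in $\{\varrho\ge R\}$ consists of trajectories common to all the Liouville fields involved. Hence $\psi_1$ fixes $\sigma\ell$, and $\sigma\ell=J\circ\sigma\iota$.

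*Step 2: pushing $\sigma\iota$ into a Darboux cone.* In coordinates $(q,p,x,y)$ on $T^*I^n\times\mathbb C$, the image of $\sigma\iota$ is $\{q=0,\ x=0\}$. Choose a smooth non-decreasing function $\varphi>0$ with $\varphi(t)=t^{1/4}$ for large $t$. Put $g(p,y)=y\,\varphi(|p|^2+y^4)$, which has weight one outside a compact set. For small $\epsilon\geq0$, the graphs
$$\{q=\epsilon\,\partial_pg,\quad x=\epsilon\,\partial_yg\}$$
form an isotopy of planes starting at $\sigma\iota$.

Fix $\epsilon>0$ and call the resulting plane $\iota_1$. Since $\partial_yg\ge\varphi$, it lies in a set
$$\Delta=\{x\ge a,\ |y|\le Cx,\ \max_i|p_i|\le Cx^2\},\qquad a>0.$$
On this set $\lambda=x^2\big((p/x^2)\,dq-d(y/2x)\big)$, so $\Delta$ is a Darboux cone.

Therefore $\sigma\ell$ is homotopic to $J|_\Delta\circ\iota_1$, which factors through $\operatorname{Emb}(\Delta,X_{N+1})$. The core of $X_{N+1}$ has codimension $d+2N+2$. Now apply Lemmas 3.1 and 3.2. ∎

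### 3.2 A convenient model for $\operatorname{Pl}^\circ\to\operatorname{Pl}$

**Notation 3.4.** Regard $Q$ as an open subset of a closed manifold $\hat Q$, for instance a double. Put $\hat X_N=T^*\hat Q\times\mathbb C^N$. Its core is $\hat Q$, and we write $\hat X_N^\times=\hat X_N\setminus\hat Q$.

Let $\mathcal G_N$ be the space of $C^1$ functions $F(q,x)$ on $\hat Q\times\mathbb R^N$ that are positively homogeneous of degree two in $x$. The graph $\Gamma_F\subset\hat X_N$ of $dF$ is invariant under the flow.

For $\ell\in\operatorname{Pl}_N$, let $C(\ell)\subset\hat X_N^\times$ be the union of the full orbits through the end of $\ell$. Define
$$\mathcal E_N=\{(\ell,F)\in\operatorname{Pl}_N\times\mathcal G_N:\ C(\ell)\cap\Gamma_F=\emptyset\}.$$
This is an open condition, because $\hat X_N^\times/\mathbb R_{>0}$ is compact. The locus $F=0$ is $\operatorname{Pl}^\circ_N$.

**Lemma 3.5.** *The inclusion $\operatorname{Pl}^\circ_N\to\mathcal E_N$ is an equivalence.*

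*Proof.* Take a compact family $(\ell,F)$. After applying a linear smoothing operator, we may assume that $F$ is smooth for $x\ne0$. Put
$$\nu=(|p|^2+|x|^4+|y|^4)^{1/2},$$
and let $\tilde\nu>0$ be smooth and equal to $\nu$ outside a compact set. Fix a cutoff $\gamma$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$, with $|\gamma'|\le3$.

The Hamiltonian $H=\gamma\big(|x|^2/\delta\tilde\nu\big)\,F$ is smooth, and has weight one outside a compact set. For small $\delta$ it equals $F$ near the ends of all the graphs $\Gamma_{sF}$, $0\le s\le1$. So its flow $\psi_s$, with the appropriate sign, carries the end of $\Gamma_F$ to that of $\Gamma_{(1-s)F}$.

Moreover $\partial_pH=O(\delta)$, so $\psi_s\ell$ still lies over $Q$ for small $\delta$. The homotopy $(\psi_s\ell,(1-s)F)$ ends in $\operatorname{Pl}^\circ_N$, and is constant where $F=0$. ∎

**Construction 3.6 ($\tau$).** Let $\mathsf J$ be the Hessian of $\mathfrak q$, so that $\mathsf J^2=1$. Define linear symplectic maps of $\mathbb C^2=T^*\mathbb R^2$ by
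$$A_s(w,\eta)=\big(w-s\mathsf J\eta,\ \eta+s\mathsf J(w-s\mathsf J\eta)\big).$$
They preserve $\lambda$ and carry $\mathbb R^2$ to $\Gamma_{s\mathfrak q}$. The map $A=A_1$ carries $i\mathbb R^2$ to $\mathbb R^2$. We also write $A$ and $\mathfrak q$ for direct sums of copies of these.

For any gauge, the part of $\sigma_\rho\ell$ on which the new coordinate $y$ vanishes is exactly $\ell$. Hence
$$(\ell,F)\in\mathcal E_N\ \Longrightarrow\ (A\sigma_\rho\ell,\ F+\mathfrak q)\in\mathcal E_{N+M}\quad\text{for every even $M$ and every gauge }\rho.\tag{3.1}$$
Put $\tau\ell=A\sigma\sigma\ell$ and $\tau(\ell,F)=(\tau\ell,F+\mathfrak q)$. Every iterate of $\tau$ has the form (3.1).

The path $(A_s\sigma\sigma\ell,\ s\mathfrak q)$ shows that $\tau$ restricts on $\operatorname{Pl}_N^\circ$ to $\sigma\sigma$, up to a homotopy compatible with the projections to $\operatorname{Pl}$. Write $\mathcal E_\infty$ and $\operatorname{Pl}_\infty$ for the colimits along $\tau$. Propositions 2.10 and 3.3 and Lemma 3.5 now identify
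$$\hom(pt,T^*Q)\to\operatorname{Fr}^U(T^*Q)\qquad\text{with}\qquad\mathcal E_\infty\to\operatorname{Pl}_\infty.\tag{3.2}$$

### 3.3 Lifting isotopies

For $G(q,x,w)\in\mathcal G_{N+M}$, put
$$\operatorname{Red}G=\{(q,\partial_qG,x,\partial_xG):\ \partial_wG=0,\ (x,w)\ne0\}\subset\hat X_N .$$
When $M=0$, this is $\Gamma_G\cap\hat X_N^\times$.

**Lemma 3.7.** *Let $F\in\mathcal G_N$. Let $\phi_s$, $0\le s\le1$, be an isotopy of $\hat X_N^\times$ that starts at the identity and preserves $\lambda$. Put $\phi_s=\mathrm{id}$ for $s\le0$. Then there are an even $M$ and a path $G_s\in\mathcal G_{N+M}$, $-1\le s\le1$, with*
$$G_{-1}=F+\mathfrak q,\qquad \operatorname{Red}G_s\subset\phi_s(\operatorname{Red}F).$$
*The same holds for compact families.*

*Proof.* Cover $\hat Q$ by finitely many open balls, each relatively compact in a chart $\mathbb R^d$. We can write $\phi_s=\phi_s^k\circ\cdots\circ\phi^1_s$, where each $\phi^i_s$ starts at the identity, is supported over one ball, and is as $C^1$-close to the identity as we like. To do so, subdivide the time interval. On each piece, compare the flows of successive partial sums of the Hamiltonian with respect to a partition of unity.

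Fix one such factor $\phi$, supported over the ball $B$. Let $F\in\mathcal G_{N+M}$ be any function with $\operatorname{Red}F\subset\hat X^\times_N$. We construct a function whose reduction lies in $\phi(\operatorname{Red}F)$. The smallness required of $\phi$ will not depend on $F$.

*Step 1: new variables.* Introduce $\alpha,\beta\in\mathbb R^d$ and $u,v\in\mathbb R^N$, and put
$$R=|(x,w,\alpha,\beta,u,v)|,\qquad a=\alpha/R,\qquad p=R\beta .$$
With the other variables fixed, $(\alpha,\beta)\mapsto(a,p)$ is a local diffeomorphism except where $\alpha$ is the only non-zero variable among $x,w,\alpha,\beta,u,v$. Indeed, a vector in its kernel has the form $\kappa(\alpha,-\beta)$, with $\kappa=dR/R=\kappa(|\alpha|^2-|\beta|^2)/R^2$.

Choose a smooth $m:\hat Q\times\mathbb R^d\to\hat Q$ with $m(q,0)=q$ for all $q$, and $m(q,a)=q+a$ for $q$ near $\bar B$. For $0\le t\le 1$ define
$$\Theta_tF=F\big(m(q,ta),\,x+tu,\,w\big)-\alpha\cdot\beta-u\cdot v .$$
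This is $C^1$ and homogeneous of degree two, and $\Theta_0F=F+\mathfrak q$.

We claim that $\operatorname{Red}\Theta_tF\subset\operatorname{Red}F$. Where $\alpha$ is the only non-zero variable, $\partial_\beta\Theta_tF=-\alpha\ne0$. Elsewhere we may use $(a,p)$ as coordinates, and $\alpha\cdot\beta=a\cdot p$. At a fiberwise critical point we find $a=0$, $u=0$ and $\partial_wF=0$, and $(p,v)$ depends linearly on $dF$. In particular $(x,w)\neq0$, as otherwise all the variables would vanish. The derivative in $(q,x)$ is that of $F$. This proves the claim.

*Step 2: the generating function of $\phi$.* Write $b=(q,x)$ and $\phi(b,\xi)=(b',\xi')$. As $\phi$ is $C^1$-small, $(b,\xi)\mapsto(b',\xi)$ is an equivariant diffeomorphism of the complement of the core. The form $(\xi'-\xi)\,db'+(b-b')\,d\xi$ is closed and has weight one. It therefore equals $dS$ for a function $S(b',\xi)$ of weight one, and
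$$b=b'+\partial_\xi S,\qquad \xi'=\xi+\partial_{b'}S .$$
The function $S$ is supported over $B$. We may assume that $|S|\le\nu/8$ and $|\partial_pS|\le1/8$. With $\nu$ and $\gamma$ as in Lemma 3.5, define
$$G=\Theta_1F+\gamma\big(\nu/\delta R^2\big)\,S .$$
Here $S$ and $\nu$ are evaluated at $b=(q,x)$ and $\xi=(p,v)$. The cutoff removes the singular locus of $S$, so $G$ is $C^1$ and homogeneous.

*Step 3: the reduction of $G$.* Over $q\notin B$ we have $G=\Theta_1F$ and $\phi=\mathrm{id}$, so Step 1 applies.

Suppose $q\in B$ and $\nu>\delta R^2$. Then $(x,\beta,v)\ne0$, so $(a,p)$ are coordinates. With $e=(a,u)$,
$$G=F(b+e,w)-\xi\cdot e+S(b,\xi).$$
The critical point equations are $\partial_wF=0$, $\xi=\partial_bF(b+e,w)$ and $e=\partial_\xi S$. They give $\partial_bG=\xi+\partial_bS$. So the corresponding point of $\operatorname{Red}G$ is $\phi(b+e,\xi)$. The point $(b+e,\xi)$ lies outside the core, so it belongs to $\operatorname{Red}F$.

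It remains to exclude critical points with $q\in B$ and $\nu\le\delta R^2$, for small $\delta$. Normalize $R=1$, so that $|\beta|\le\delta$ and $|x|,|v|\le\sqrt\delta$. By homogeneity, the derivative of $\gamma S$ in $\beta$ has norm at most $\frac18+\frac38+O(\delta)$. Its derivatives in $w,\alpha,u,v$ are $O(\sqrt\delta)$.

If such critical points existed for a sequence $\delta\to0$, they would accumulate at a point with $R=1$ and $x=\beta=v=0$, at which
$$|\partial_\beta\Theta_1F|\le\tfrac12,\qquad\partial_{(w,\alpha,u,v)}\Theta_1F=0.$$
The $v$-derivative gives $u=0$, and the $\beta$-derivative gives $|\alpha|\le\frac12$. Hence $w\ne0$, and $(\alpha,w)\mapsto(\alpha/R,w)$ is a local diffeomorphism there. The remaining equations then say that $dF=0$ at $(q+\alpha,0,w)$. So $\operatorname{Red}F$ meets the core, which is a contradiction. The same argument gives one $\delta$ for a compact family.

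*Step 4: iteration.* Apply the construction to $\phi^1_s,\dots,\phi^k_s$ in turn, with $s$ as a parameter. This defines $G_s$ for $s\ge0$. At $s=0$ every $S$ vanishes, so $G_0$ is obtained from $F$ by $k$ operations $\Theta_1$. Replacing each of them by $\Theta_{1+s}$ defines $G_s$ for $s\le0$. ∎

### 3.4 The fiber

Fix $q_0\in Q$. For $N$ even, let $\ell_0\in\operatorname{Pl}_N$ be obtained by applying $\tau$ repeatedly to a linear parametrization of $T^*_{q_0}Q$. Its image is $T^*_{q_0}Q\times\mathbb R^N$. It is equivariant everywhere, so $\sigma_\rho\ell_0$ does not depend on $\rho$.

The strict fiber of $\mathcal E_N\to\operatorname{Pl}_N$ over $\ell_0$ is
$$\{F\in\mathcal G_N:\ F(q_0,-)\in\mathcal F_N\}.$$
Restriction to $q_0$ is an equivalence from this space to $\mathcal F_N$, and it commutes with stabilization.

**Proposition 3.8.** *The strict fiber of $\mathcal E_\infty\to\operatorname{Pl}_\infty$ over $\ell_0$ maps by an equivalence to the homotopy fiber. Hence there is a fiber sequence*
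$$\mathcal F\to\hom(pt,T^*Q)\to\operatorname{Fr}^U(T^*Q).$$
*The inclusion of an open neighborhood of $q_0$ into $Q$ induces an equivalence on these fibers.*

*Proof.* A relative homotopy class is given by a family of pairs $(\ell^z_0,F^z)\in\mathcal E_N$, for $z\in D^i$, together with paths $\ell^z_s$ in $\operatorname{Pl}_N$ ending at $\ell_1^z=\ell_0$. The paths are constant for $z\in\partial D^i$. Extend them constantly to $s\le0$.

By Legendrian isotopy extension in the closed contact manifold $\partial_\infty\hat X_N$, there are isotopies $\phi^z_s$ preserving $\lambda$ with $\phi^z_sC(\ell^z_0)=C(\ell^z_s)$. Lemma 3.7 gives functions $G^z_s$ whose reductions lie in $\hat X_N^\times\setminus C(\ell^z_s)$. It follows that
$$\Gamma_{G^z_s}\ \text{ meets }\ \big(C(\ell^z_s)\cup\hat Q\big)\times\mathbb R^M\ \text{ only in the core.}\tag{3.3}$$

Let $\rho$ be a gauge on $\mathbb R^M$, and put $\rho_\epsilon(y)=\rho(\epsilon y)$. For a plane $\ell$, the image of $\sigma_{\rho_\epsilon}\ell$ consists of the points
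$$\big(\rho_\epsilon(y)\cdot\ell(v),\ -f(v)\nabla\rho_\epsilon(y),\ y\big).$$
If $v$ lies outside a fixed compact set, such a point is in $C(\ell)\times i\mathbb R^M$. If $v$ lies in that compact set and $y$ is large, rescale so that $|y|=1$. The rescaled point then tends to $\hat Q\times iS^{M-1}$ as $\epsilon\to0$.

So for small $\epsilon$, the cone $C(A\sigma_{\rho_\epsilon}\ell)$ lies in any given conical neighborhood of $(C(\ell)\cup\hat Q)\times\mathbb R^M$. By (3.3) and compactness,
$$(A\sigma_{\rho_\epsilon}\ell^z_s,\ G^z_s)\in\mathcal E_{N+M}\qquad\text{for all $z$ and $s$.}$$

Now stabilize the given class $M/2$ times. Using (3.1), deform the gauge linearly to $\rho_\epsilon$. Then follow the path just constructed from $s=-1$ to $s=1$, retaining at time $s$ the remaining part of the path of planes. This homotopy keeps $\partial D^i$ in the strict fiber, and it ends in the strict fiber. The class is therefore trivial.

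The fiber sequence follows from (3.2). For the last claim, use the same $\hat Q$ for both manifolds. The two strict fibers then coincide. ∎

**Remark 3.9 (The linear case).** Take $Q=pt$, and restrict to linear planes and quadratic forms. The same proof applies, with $\phi_s$ linear, $S$ quadratic, and no cutoff. It gives a fiber sequence $\mathbb Z\times BO\to O\to U$, where $\mathbb Z\times BO$ is the stable space of non-degenerate quadratic forms. This is the generating function form of Bott periodicity; compare [L]. It maps to the sequence of Proposition 3.8, so
$$\mathbb Z\times BO\ \simeq\ O\times_{\mathcal M}\mathcal F.\tag{3.4}$$

## 4. Proofs of the main results

### 4.1 Smooth structures on a finite spectrum

Let $H(\Sigma)$ be the space of $h$-cobordisms on a compact manifold $\Sigma$ of large dimension. We use three standard facts; see [W] and [CP, §2].

1. The lower and upper stabilizations $H(\Sigma)\to H(\Sigma\times I)$ have connectivity tending to infinity with $\dim\Sigma$ [I]. Their colimit is $\mathcal H(\Sigma)$.
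2. The connectivity of $\mathcal H(\Sigma)\to\mathcal H(\Sigma')$ tends to infinity with that of $\Sigma\to\Sigma'$.
3. The embeddings of an $h$-cobordism into a manifold with boundary component $\Sigma$, relative to $\Sigma$, form a contractible space.

The following argument adapts Waldhausen's analysis of partitions [W].

**Proposition 4.1.** *Every fiber of $c$ is equivalent to $\mathcal H(pt)$.*

*Proof.* Every finite complex has a regular neighborhood in a sphere. So, after shifting by a quadratic form, every finite spectrum is $c(F)$ for some $F\in\mathcal F_N$.

Let $W_{k,l}$ be the submanifold associated with $F+|a|^2-|b|^2$, where $a\in\mathbb R^k$ and $b\in\mathbb R^l$. Adding a square replaces a submanifold $W$ by a rounded $W\times I$. Subtracting a square does the same to the complement of $W$. The natural inclusion of the join $W_F*S^{l-1}$ into $W_{k,l}$ is a homotopy equivalence.

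Let $\Phi_{k,l}$ be the fiber over $W_{k,l}$ of the map from $\mathcal F_{N+k+l}$ to the ∞-groupoid of finite spaces. The colimit of that ∞-groupoid along suspension is $(\mathsf{Sp}^{\rm fin})^\simeq$. So the fiber of $c$ is $\operatorname{colim}_{k,l}\Phi_{k,l}$. Without changing the colimit, we keep only those components of $\Phi_{k,l}$ whose submanifolds have a spine of codimension at least three.

Write $W=W_{k,l}\subset S^m$. By fact 3, $H(\partial W)$ is equivalent to the space of submanifolds obtained from $W$ by attaching an $h$-cobordism inside $S^m$. This gives a map $H(\partial W)\to\Phi_{k,l}$. We claim that it is highly connected when $k\gg l$.

Compare the fibers of the two spaces over a submanifold $W'\subset S^m$. For $\Phi_{k,l}$, the fiber is the space of homotopy equivalences $W\to W'$. For $H(\partial W)$, isotopy extension identifies it with a union of components of
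$$\operatorname{fib}\big(\operatorname{Emb}(W,\operatorname{int}W')\to\operatorname{Emb}(W,S^m)\big),$$
where $\operatorname{Emb}$ now denotes smooth embeddings. The components are those for which the complement of $W$ in $W'$ is an $h$-cobordism. By the assumption on spines, these are the ones for which $W\to W'$ is a homotopy equivalence.

Now $W$ has a spine whose dimension does not depend on $k$. General position and immersion theory show that the displayed fiber maps to $\operatorname{Map}(W,W')$ by a highly connected map. This proves the claim.

Raising $k$ multiplies an attached $h$-cobordism by $I$, and raising $l$ does so from the other side. These are the lower and upper stabilizations, followed by extension along the inclusion of $\partial W\times I$ in the new boundary.

The map $\partial W_{k,l}\to W_{k,l}$ is $(k-1)$-connected, and $W_{k,l}$ is $(l-2)$-connected. By facts 1 and 2, the inclusion of a disk $D\subset\partial W_{k,l}$ therefore induces a highly connected map $H(D)\to H(\partial W_{k,l})$. These maps are compatible with the stabilizations. Pass to the colimit along a cofinal sequence with $k\gg l$. ∎

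### 4.2 Maps out of a cotangent bundle

**Proposition 4.2.** *Restriction to disks in $P$ is an equivalence*
$$\hom(T^*P,T^*Q)\to\operatorname{Map}_O\big(\operatorname{Fr}P,\ \hom(pt,T^*Q)\big).$$

*Proof.* Arrange that $\dim P=\dim Q$, and put $X=T^*Q$. We use tame embeddings. Every map and homotopy below commutes strictly with taking the product with an identity map. We therefore omit the stabilizing factors from the notation, and make all claims about the colimits.

Let $D_p\subset T_pP$ be the unit disk. Choose embeddings $e_p:D_p\to P$ by pushing $P$ into its interior and using a rescaled exponential map. Let $\mathcal S$ be the space of smooth families $(h_p,j_p)_{p\in P}$ of tame embeddings $T^*D_p\to X$, where $h$ is required to be tame on $X\times P$.

Lemma 2.5, with parameters, identifies $\mathcal S$ with the space of sections of the bundle over $P$ with fibers $\hom(T^*D_p,X)$. This is the target of the proposition. The map in question is $r(h,j)=(h,\ j\circ T^*e_p)_{p\in P}$.

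Choose a compact codimension zero submanifold $\Omega\subset I^M$ and a smooth homotopy equivalence $\pi:\Omega\to P$, defined on a neighborhood of $\Omega$. Let $E\to\Omega$ be the bundle with fibers $D_{\pi u}$. We define a map
$$m:\mathcal S\to\operatorname{Emb}^t(T^*E,\ X\times T^*\mathbb R^M).$$

Given a point of $\mathcal S$, put $\tilde h(z,u)=h_{\pi u}(z)$, cut off in $u$ outside $\Omega$. Define $\bar j:T^*E\to X\times\Omega$ by restricting a covector over $u$ to $D_{\pi u}$ and applying $j_{\pi u}$. The form $\lambda_{T^*E}-\bar j^*(\lambda+d\tilde h)$ vanishes on the fibers of $T^*E\to\Omega$. So it equals $\eta\cdot du$ for a unique function $\eta:T^*E\to\mathbb R^M$.

Adding $\eta_0\,du$ to a covector preserves $\bar j$ and adds $\eta_0$ to $\eta$. Hence $(\bar j,\eta)$ is an embedding, and $|\xi|$ is proper on it. We let $m$ assign this embedding, paired with $\tilde h$. It is the unique lift of $\bar j$ that pulls $\lambda+d\tilde h+\eta\,du$ back to the canonical form.

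*The composite $mr$.* Define $e:E\to P\times I^M$ by $e(u,v)=(e_{\pi u}(v),u)$. By uniqueness, the embedding underlying $mr(h,j)$ is $(j\times\mathrm{id})\circ T^*e$. The map $e$ is a codimension zero embedding and a homotopy equivalence, so it is an equivalence in $\mathsf{Mfld}^\diamond$ by [T]. Taking the product with $T^*I^M$ is also an equivalence on mapping spaces. So $mr$ is an equivalence.

*The composite $r'm$.* Let $\Omega'\subset\operatorname{int}\Omega$ be a compact deformation retract. For $u\in\Omega'$ and small $\epsilon$, parallel transport along segments identifies the part of $E$ over $u+\epsilon I^M$ with $D_{\pi u}\times\epsilon I^M$. Let $r'$ be restriction to this family of disks, parametrized by $\Omega'$.

The value of $r'm$ at $u$ is the lift constructed above, for the family $t\mapsto j_{\pi(u+t)}$ with $t\in\epsilon I^M$. Replace $t$ by $st$ in this family and let $s$ go to $0$. Then translate $u$ to the origin of $\mathbb R^M$. This is a homotopy from $r'm$ to the map sending $(j_p)$ to $(j_{\pi u}\times\mathrm{id})_{u\in\Omega'}$. That map is an equivalence, because $\Omega'\to P$ is.

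By the two-out-of-six property, $r$ is an equivalence. ∎

### 4.3 Proofs of Theorems 1.1 and 1.2

Theorem 1.2 is Proposition 3.8 for $Q=pt$, together with Proposition 4.1.

For Theorem 1.1, composition gives a map of $\mathcal M$-spaces
$$\operatorname{Fr}Q\times_O\mathcal M\to\hom(pt,T^*Q).$$
It lies over the equivalence $\operatorname{Fr}Q\times_OU\simeq\operatorname{Fr}^U(T^*Q)$. On the fibers over the frame of $T_{q_0}^*Q$, it is the map induced by a chart around $q_0$. This is an equivalence by Proposition 3.8. Such frames meet every component of $\operatorname{Fr}^U(T^*Q)$, so the displayed map is an equivalence.

Proposition 4.2 now gives the formula for $\hom(T^*P,T^*Q)$. The reformulation follows because $-\times_O\mathcal M$ is left adjoint to restriction along $O\to\mathcal M$. ∎

### 4.4 Proofs of the corollaries

*Proof of Corollary 1.3.* The space $\mathcal H(pt)$ is connected by the $h$-cobordism theorem. So $c$ is a bijection on $\pi_0$, and $\pi_0\mathcal M=\pi_0\mathcal F/\pi_1U$.

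Lift a generator of $\pi_1U$ to a path $(\ell_s,G_s)$ of linear planes and quadratic forms, as in Remark 3.9. The exact sequence $\pi_1U\to\mathbb Z\to\pi_0O\to0$ shows that the index of $G_s$ changes by $\pm2$. For any $F\in\mathcal F_N$, the path $(\ell_0\times\ell_s,\ F+G_s)$ lifts the same generator. So the generator acts by $\Sigma^{\pm2}$.

Let $\tilde F$ be a smooth function equal to $F$ outside a compact set; we may assume $F$ is smooth away from $0$. The path $(\Gamma_{-s\tilde F},(1-s)F)$ joins $(\ell_0,F)$ to the graph of $-d\tilde F$. This graph is the disk that [AS] associates with a codimension zero submanifold of the sphere. Finally, by Theorem 1.1, every map $pt\to T^*Q$ is a point of $\mathcal M$ followed by a chart. ∎

*Proof of Corollary 1.4.* Let $\mathcal T$ be the component of $\mathcal F$ over the sphere spectrum. It is the stable space of unknotted solid tori $S^{l-1}\times D^k\subset S^{k+l-1}$. Requiring these to agree with a hemisphere near one boundary point changes this space by a highly connected map, and gives Waldhausen's space of tubes. The inclusion $BO\to\mathcal T$ of the quadratic forms is his rigid tube map.

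Its fiber $\mathcal N$ is the fiber of the Hatcher–Waldhausen map $G/O\to\mathcal H(pt)$ [W, §3]. By the work of Bökstedt and Rognes [B, R], $\mathcal N$ is connected with finite homotopy groups, and $\pi_8\mathcal N$ has order $8$. See [K, §1 and Table 1].

By (3.4), every fiber of $O\to\mathcal M$ is empty or equivalent to $\mathcal N$. By Theorem 1.1 and [T], a non-empty fiber of the map in the corollary is therefore the space of sections of a fibration over $P$ with fiber $\mathcal N$. Obstruction theory gives the finiteness statement. The last statement follows from the exact sequence
$$\pi_9O\to\pi_9\mathcal M\to\pi_8\mathcal N\to\pi_8O=\mathbb Z/2 .\qquad ∎$$

### 4.5 The terminal object (proof of Theorem 1.5)

The fiber of $\operatorname{colim}_XX\to BU$ is $\operatorname{colim}_X\operatorname{Fr}^U(X)$. We show that it is contractible.

In $T^*I^n$, a set of the form $\{p_1\ge a,\ \max_i|p_i|\le Cp_1\}$ with $a>0$ is a Darboux cone. Step 2 of Proposition 3.3 produced a plane inside a Darboux cone, and contact dilations move it into the interior of any other. Reparametrize it to have weights one, and take a small Weinstein neighborhood. This gives a sectorial embedding $\zeta:T^*I^n\to T^*I^n$ with image in such a set. We regard $\zeta$ as a point of $\mathcal M$.

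Construction 2.6 multiplies $p$ by $\rho(y)$, which is bounded below by a positive multiple of $1+|y|$. So every $\sigma^k\zeta$ also has image in a Darboux cone $\Delta$, after rescaling the new base coordinates to lie in $I$. On $\operatorname{Emb}(T^*I^{n+k},X')$, precomposition with $\sigma^k\zeta$ therefore factors through $\operatorname{Emb}(\Delta,X')$. Here $X'$ is the stabilization of $X$ of the appropriate dimension, and the codimension of its core tends to infinity with $k$.

Precomposition with $\zeta$ acts on $\operatorname{Fr}^U(X)$ by an element of $U$, hence by an equivalence. Lemmas 3.1 and 3.2 give an equivalence, natural in $X$,
$$\operatorname{colim}\big(\hom(pt,X)\xrightarrow{\zeta^*}\hom(pt,X)\xrightarrow{\zeta^*}\cdots\big)\ \simeq\ \operatorname{Fr}^U(X).$$
The colimit over $X$ of the corepresentable functor $\hom(pt,X)$ is contractible. Colimits commute with one another, so $\operatorname{colim}_X\operatorname{Fr}^U(X)$ is contractible. ∎

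## References

[ACGK] M. Abouzaid, S. Courte, S. Guillermou, T. Kragh, *Twisted generating functions and the nearby Lagrangian conjecture*, Duke Math. J. 174 (2025), 949–1011.

[AS] M. Abouzaid, P. Seidel, *Altering symplectic manifolds by homologous recombination*, arXiv:1007.3281.

[B] M. Bökstedt, *The rational homotopy type of $\Omega\mathrm{Wh}^{\mathrm{Diff}}(*)$*, Lecture Notes in Math. 1051 (1984).

[C] Yu. Chekanov, *Critical points of quasi-functions and generating families of Legendrian manifolds*, Funct. Anal. Appl. 30 (1996).

[CE] S. Courte, T. Ekholm, *Lagrangian fillings and complicated Legendrian unknots*, arXiv:1712.07849.

[CP] S. Courte, N. Porcelli, *On the parametrised Whitehead torsion of families of nearby Lagrangian submanifolds*, arXiv:2506.06110.

[EG] Y. Eliashberg, M. Gromov, *Lagrangian intersection theory: finite-dimensional approach*, Amer. Math. Soc. Transl. 186 (1998).

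[G] A. Givental, *Nonlinear generalization of the Maslov index*, Adv. Soviet Math. 1 (1990).

[Ge] H. Geiges, *An introduction to contact topology*, Cambridge University Press, 2008.

[I] K. Igusa, *The stability theorem for smooth pseudoisotopies*, K-Theory 2 (1988).

[K] T. Kragh, *Generating functions in $\mathbb R^{2n}$ and the Hatcher–Waldhausen map*, arXiv:1804.02557.

[L] F. Latour, *Transversales lagrangiennes, périodicité de Bott et formes génératrices pour une immersion lagrangienne dans un cotangent*, Ann. Sci. École Norm. Sup. 24 (1991).

[LS] O. Lazarev, Z. Sylvan, *Prime-localized Weinstein subdomains*, arXiv:2009.09490.

[LST1] O. Lazarev, Z. Sylvan, H. L. Tanaka, *The ∞-category of stabilized Liouville sectors*, arXiv:2110.11754.

[LST2] O. Lazarev, Z. Sylvan, H. L. Tanaka, *Localization and flexibilization in symplectic geometry*, arXiv:2109.06069.

[OAI] OpenAI, *A counterexample to the nearby Lagrangian conjecture*, preprint, September 2026.

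[R] J. Rognes, *Two-primary algebraic K-theory of pointed spaces*, Topology 41 (2002).

[S] J.-C. Sikorav, *Problèmes d'intersections et de points fixes en géométrie hamiltonienne*, Comment. Math. Helv. 62 (1987).

[T] H. L. Tanaka, *Spaces over $BO$ are thickened manifolds*, arXiv:2307.09647.

[W] F. Waldhausen, *Algebraic K-theory of spaces, a manifold approach*, CMS Conf. Proc. 2 (1982).

[WJR] F. Waldhausen, B. Jahren, J. Rognes, *Spaces of PL manifolds and categories of simple maps*, Ann. of Math. Studies 186 (2013).
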